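\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{observation}{Observation}
\newtheorem{proposition}{Proposition}
\newtheorem*{claim}{Claim}
\newcommand{\Bal}{\mathsf{Bal}}
\newcommand{\bal}{\mathsf{balance}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\BSM}{\textsc{Balanced Stable Marriage}}
\newcommand{\VC}{\textsc{Vertex Cover}}

\begin{document}
\title{Balanced Stable Marriage: How Close Can One Get?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\BSM\ asks for a stable matching that minimizes the total dissatisfaction of the worse-off side. Feder gave a $2$-approximation in 1995. We determine the best polynomial-time ratio, including the exponent of its second-order term: unless NP has randomized algorithms of time $2^{s^{\xi}}$ on inputs of size $s$ for every $\xi>0$, it is $2-(\log n)^{-1/2+o(1)}$. We also show that the least additive error by which a feasible target can be approached is the geometric mean of the two above-guarantee parameters of Gupta, Roy, Saurabh and Zehavi. The lower bounds come from a gap theorem for bipartite graphs. The same theorem shows that the threshold of \VC\ is $2-(\log n)^{-1/2+o(1)}$ as well, so Karakostas's algorithm is essentially optimal.
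\end{abstract}

\section{Introduction}\label{sec:intro}

Many markets, such as those assigning doctors to hospitals or pupils to schools, have two sides whose members rank each other. Their basic model is \textsc{Stable Marriage} \cite{GS,GI,Manlove}. There is a set $M$ of men and a set $W$ of women, with $n=|M|+|W|$. Every person $a$ strictly orders some people of the other side, and $p_a(b)$ is the position of $b$ in this list. Acceptability is mutual. A matching of acceptable pairs is \emph{stable} if it has no \emph{blocking pair}: an acceptable pair in which each member is unmatched or prefers the other to the assigned partner.

Gale and Shapley \cite{GS} proved that stable matchings exist. There may be many, and the two sides disagree about them. Define the \emph{costs} of a stable matching $\mu$ by
\[c_M(\mu)=\sum_{(m,w)\in\mu}p_m(w),\qquad c_W(\mu)=\sum_{(m,w)\in\mu}p_w(m).\]
Their minimum values $O_M$ and $O_W$ are attained by the man-optimal and the woman-optimal stable matching, respectively. Three compromises are classical. Minimizing $c_M+c_W$ takes polynomial time \cite{ILG}, and minimizing $|c_M-c_W|$ is NP-hard \cite{Kato}. The third, \BSM, minimizes $\bal(\mu)=\max\{c_M(\mu),c_W(\mu)\}$. We write $\Bal$ for its optimum.

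Feder \cite{Feder} showed that computing $\Bal$ is NP-hard and gave a $2$-approximation. For lists of length at most $\ell$, the ratio $2-1/\ell$ is known \cite{Manlove}. Gupta, Roy, Saurabh and Zehavi \cite{GRSZ} studied whether $\Bal\le k$ under the parameters
\[t_{\min}=k-\min\{O_M,O_W\}\qquad\text{and}\qquad t_{\max}=k-\max\{O_M,O_W\}.\]
They proved fixed-parameter tractability for the first and W[1]-hardness for the second. These results leave open how close to the optimum one can get in polynomial time. To our knowledge, the literature neither excludes an approximation scheme nor gives a constant ratio below $2$.

The same factor appears for \VC, where the best known ratio is $2-\Theta(1/\sqrt{\log n})$, due to Karakostas \cite{Kar}. Every constant below $\sqrt2$ is NP-hard to achieve \cite{KMS}, and every constant below $2$ is hard under the Unique Games Conjecture \cite{KR}. A recent preprint \cite{OAI} announces NP-hardness for every constant below $2$. These results concern fixed ratios and do not determine the second-order term.

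\paragraph{Our Contribution.}
Our lower bounds use the following standard assumption \cite{Khot}.

\medskip\noindent\textbf{Hypothesis H.} \emph{For some $\xi>0$, no bounded-error randomized algorithm decides SAT on formulas of size $s$ in time $2^{O(s^{\xi})}$.}\medskip

This is stronger than $\mathrm{P}\ne\mathrm{NP}$. It is much weaker than the randomized Exponential Time Hypothesis, and the recently reported slightly subexponential algorithms for 3-SAT (see \cite{MIT}) do not affect it. We obtain three main results.
\begin{itemize}
\item \BSM\ has a randomized $(2-\Omega(1/\sqrt{\log n}))$-approximation (Section~\ref{sec:alg}). Under H, it has no $(2-(\log n)^{-1/2+\varepsilon})$-approximation for any fixed $\varepsilon>0$ (Section~\ref{sec:hard}).
\item If $\Bal\le k$, a stable matching of balance at most $k+\sqrt{t_{\min}t_{\max}}$ can be found in polynomial time (Section~\ref{sec:alg}). Under H, the coefficient $1$ of the square root is optimal for every fixed rational pair of proportions $O_M/k,\,O_W/k\in[0,1)$ (Section~\ref{sec:hard}).
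\item Under H, \VC\ has no $(2-(\log n)^{-1/2+\varepsilon})$-approximation. Moreover, \textsc{Min 2CNF Deletion} has no $(\log n)^{1/2-\varepsilon}$-approximation, which matches the exponent in the $O(\sqrt{\log n})$ ratio of \cite{ACMM} (Section~\ref{sec:vc}).
\end{itemize}

All the lower bounds come from one promise problem. Let $G$ be a bipartite graph with left side $Y$ and right side $X$. For a set $A$ contained in one side, let $\nu(A)$ be its \emph{density} in that side, and let $\Gamma(A)$ be its neighborhood. Call $G$ \emph{$\eta$-ordered} if $Y$ has an ordering in which every prefix $S$ satisfies $\nu(\Gamma(S))\le\nu(S)+\eta$. Call $G$ \emph{$\eta$-dispersing} if there is an edge between any $A\subseteq Y$ and $B\subseteq X$ with $\nu(A),\nu(B)>\eta$.

\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
\textsc{Gap Ordering}$(\varepsilon)$\\
\textbf{Input:} A bipartite graph $G$ with $N$ vertices on each side that is $\eta$-ordered or $\eta$-dispersing, where $\eta=(\log N)^{-1/2+\varepsilon}$.\\
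\textbf{Question:} Is $G$ $\eta$-ordered?
\end{minipage}}\medskip

We prove in Section~\ref{sec:gap} that this problem is hard. For \emph{constant} $\eta$, a gap of this kind was obtained by Bansal and Khot \cite{BK} from a strengthened Unique Games Conjecture. Manurangsi \cite{Manurangsi} obtained a related gap for bicliques from the Small Set Expansion Hypothesis. Our proof uses neither conjecture. It amplifies a much weaker gap of Khot and Saket \cite{KS} by elementary graph products. The analysis combines sprinkling, as used in the study of sharp thresholds, with an isoperimetric inequality in the line of Margulis \cite{Margulis} and Talagrand \cite{Talagrand}.

\section{Preliminaries}\label{sec:prelim}

Logarithms written $\log$ are binary, and $|G|$ is the number of vertices of $G$. Algorithms may be randomized with bounded error. Our reductions are deterministic, so the deterministic version of H suffices to exclude deterministic algorithms.

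\paragraph{Bipartite Graphs.}
A bipartite graph is \emph{$(p,q)$-narrow} if some $S\subseteq Y$ has $\nu(S)\ge p$ and $\nu(\Gamma(S))\le q$. It is \emph{$(\alpha,\beta)$-expanding} if every $A\subseteq Y$ with $\nu(A)\ge\alpha$ has $\nu(\Gamma(A))\ge\beta$. Both properties are preserved by \emph{cloning}, that is, replacing each vertex of one side by the same number of twins. A $(\delta,1-\delta)$-expanding graph is $\delta$-dispersing.

The product $G_1\otimes G_2$ has sides $Y_1\times Y_2$ and $X_1\times X_2$, and two pairs are adjacent if they are adjacent in both coordinates. We write $G^h$ for the product of $h$ copies of $G$.

\begin{observation}\label{obs:prod}
If $G_i$ is $\delta_i$-dispersing for $i=1,2$, then $G_1\otimes G_2$ is $(\delta_1+\delta_2)$-dispersing.
\end{observation}
\begin{proof}
Let $A$ and $B$ lie on opposite sides and have density above $\delta_1+\delta_2$. For each of them, the first coordinates whose section has density above $\delta_2$ form a set of density above $\delta_1$. Take an edge of $G_1$ between these two sets, and then an edge of $G_2$ between the sections at its endpoints.
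\end{proof}

\paragraph{Known Results.}
A subset of a poset is \emph{closed} if it contains all predecessors of its elements. The first proposition summarizes the theory of rotations.

\begin{proposition}[\cite{IL,ILG,GI}]\label{prop:rot}
Given an instance of \textsc{Stable Marriage}, one can compute in polynomial time a poset $(\Pi,\prec)$ and positive integers $a_\rho,b_\rho$, for $\rho\in\Pi$, with the following property. There is a polynomial-time computable bijection from closed sets to stable matchings, under which the costs of the men and the women for a closed set $S$ are
\[a(S)=O_M+\sum_{\rho\in S}a_\rho\qquad\text{and}\qquad b(S)=O_W+\sum_{\rho\notin S}b_\rho.\]
Moreover, the woman-optimal stable matching gives every man his worst partner over all stable matchings.
\end{proposition}

For any rational weights on $\Pi$, the closed sets of minimum weight have a least and a greatest member under inclusion. Both can be found by a minimum cut computation \cite{Picard}.

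The \emph{out-capacity} of a vertex set in a digraph is the total capacity of the arcs leaving it.

\begin{proposition}[\cite{ACMM}]\label{prop:acmm}
There are constants $c_0,C_0>0$ and a randomized polynomial-time algorithm that, given a capacitated digraph on $N$ vertices, finds a set $T$ with $c_0N\le|T|\le(1-c_0)N$. Its out-capacity is at most $C_0\sqrt{\log N}$ times that of any set $T^*$ with $N/3\le|T^*|\le2N/3$.
\end{proposition}

The only hardness result we use is the reduction behind the main theorem of Khot and Saket, which builds on the quasi-random PCP of \cite{Khot}.

\begin{proposition}[\cite{KS}]\label{prop:ks}
For all constants $\gamma,\tau,\xi>0$, there are a constant $\beta>0$ and a deterministic algorithm that maps a SAT formula of size $s$ to a bipartite graph in time $2^{O(s^\xi)}$. The graph is $(\beta,\gamma)$-narrow if the formula is satisfiable, and $(\tau\beta,1-\gamma)$-expanding otherwise.
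\end{proposition}

\section{Approximation Algorithms}\label{sec:alg}

This section establishes our two upper bounds. Note that $t_{\min}t_{\max}=(k-O_M)(k-O_W)$.

\begin{theorem}\label{thm:add}
In deterministic polynomial time, one can find a stable matching $\mu$ such that $\bal(\mu)\le k+\sqrt{(k-O_M)(k-O_W)}$ for every $k\ge\Bal$.
\end{theorem}

\begin{theorem}\label{thm:ratio}
For some constant $c>0$, \BSM\ has a randomized polynomial-time $(2-c/\sqrt{\log n})$-approximation algorithm.
\end{theorem}

\subsection{Two Extreme Solutions}

If $a(\emptyset)\ge b(\emptyset)$, then the man-optimal matching has balance $O_M$ and is optimal. The case $b(\Pi)\ge a(\Pi)$ is symmetric. We assume that neither holds, and apply Lagrangian relaxation.

\begin{lemma}\label{lem:pair}
In polynomial time, one can find $\lambda\in(0,1)$ and closed sets $S_1\subseteq S_2$ that both minimize $F=\lambda a+(1-\lambda)b$ over closed sets, and that satisfy $a(S_1)\le b(S_1)$ and $a(S_2)\ge b(S_2)$.
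\end{lemma}
\begin{proof}
The function $\Phi(\lambda)=\min_S\{b(S)+\lambda(a(S)-b(S))\}$, where $S$ ranges over closed sets, is concave and piecewise linear. The unique minimizer is $\Pi$ at $\lambda=0$ and $\emptyset$ at $\lambda=1$. So $\Phi$ has positive slope at $0$ and negative slope at $1$, and it attains its maximum at a breakpoint $\lambda\in(0,1)$.

At this point, some minimizer has $a-b\le0$ and some minimizer has $a-b\ge0$. Since $a-b$ increases under inclusion, the least and the greatest minimizer can serve as $S_1$ and $S_2$. Every breakpoint is a ratio of integers bounded by $2n^2$, so we can try all candidates.
\end{proof}

The balances of $S_1$ and $S_2$ are $b(S_1)$ and $a(S_2)$. Let $F^*=F(S_1)=F(S_2)$, and let $S^*$ be the closed set of an optimal matching. Then $F^*\le F(S^*)\le\Bal$.

\begin{proof}[Proof of Theorem~\ref{thm:add}]
Output the better of $S_1$ and $S_2$. From $F^*\le k$ we get
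\[(1-\lambda)(b(S_1)-k)\le\lambda(k-O_M),\qquad \lambda(a(S_2)-k)\le(1-\lambda)(k-O_W).\]
If either balance is at most $k$, we are done. Otherwise, multiplying the inequalities gives $(b(S_1)-k)(a(S_2)-k)\le(k-O_M)(k-O_W)$, and the bound follows.
\end{proof}

\subsection{Cutting Between the Extremes}

When both extremes are poor, we look for a solution between them. As in \cite{Kar}, the gain comes from a separator algorithm based on the work of Arora, Rao and Vazirani \cite{ARV}.

Let $P=S_2\setminus S_1$. A set $T\subseteq P$ is closed in $P$ exactly when $S_1\cup T$ is closed in $\Pi$.

\begin{lemma}\label{lem:cut}
In polynomial time, one can construct a capacitated digraph on $P$ in which the out-capacity of $T$ is $F(S_1\cup T)-F^*$ if $T$ is closed in $P$, and is infinite otherwise.
\end{lemma}
\begin{proof}
Give each $\rho\in P$ the supply $\lambda a_\rho-(1-\lambda)b_\rho$, which may be negative. Allow unlimited flow from $\rho$ to $\rho'$ whenever $\rho\prec\rho'$. The sets entered by no arc are exactly the closed sets. A closed set $T$ has total supply $F(S_1\cup T)-F^*\ge0$, and $P$ has total supply $0$. By the max-flow min-cut theorem, there is a nonnegative flow whose net outflow at every vertex equals its supply.

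Use this flow as the capacities of the arcs, and add the reverse of each arc with infinite capacity. A set has finite out-capacity exactly when it is closed. No flow enters a closed set, so its out-capacity is its total supply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ratio}]
In the digraph of Lemma~\ref{lem:cut}, extend each vertex $\rho$ to a group of $a_\rho$ vertices joined in both directions by infinite arcs. There are now at most $n^2$ vertices. Apply Proposition~\ref{prop:acmm}, representing infinity by a sufficiently large number. If the result has finite out-capacity, it corresponds to a closed $T\subseteq P$. Output the best of $S_1$, $S_2$ and, when defined, $S=S_1\cup T$.

For the analysis, scale all costs so that $\Bal=1$. Let $\eta=c/\sqrt{\log n}$, with $c$ small enough that
\[\eta\le\min\{0.01,\,c_0/2\}\qquad\text{and}\qquad C_0\sqrt{\log(n^2)}\,\eta\le0.4c_0.\]
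We may assume $b(S_1),a(S_2)>2-\eta$. Since $F^*\le1$, both $\lambda$ and $1-\lambda$ are at most $1/(2-\eta)$. Hence
\begin{equation}\label{eq:lambda}
\min\{\lambda,1-\lambda\}\ge\frac{1-\eta}{2-\eta}>0.49.
\end{equation}
Put $A=\lambda a$ and $B=(1-\lambda)b$, so that $F=A+B$. By \eqref{eq:lambda}, $A(S_2),B(S_1)\ge1-\eta$. Therefore $1-\eta\le F^*\le1$ and $A(S_1),B(S_2)\le\eta$.

Consider the closed set $S'=(S^*\cup S_1)\cap S_2$. The functions $A$, $B$ and $F$ are modular. Thus taking the union or intersection with a minimizer of $F$ cannot increase $F$, and $F(S')\le F(S^*)\le F^*+\eta$. Also,
\[A(S')\le A(S^*)+A(S_1)\le\lambda+\eta,\qquad B(S')\le B(S^*)+B(S_2)\le1-\lambda+\eta.\]
In particular, $A(S')\ge F^*-B(S')\ge\lambda-2\eta$. It follows that
\[A(S')-A(S_1)\ge\lambda-3\eta>\tfrac13,\qquad A(S_2)-A(S')\ge1-\lambda-2\eta>\tfrac13,\]
while $0.9\le A(S_2)-A(S_1)\le1$. So the groups of $S'\setminus S_1$ contain between one third and two thirds of the vertices, and their out-capacity is at most $\eta$.

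Proposition~\ref{prop:acmm} now gives $F(S)\le F^*+0.4c_0$ and $0.9c_0\le A(S)\le1-0.9c_0$. Thus $A(S)$ and $B(S)=F(S)-A(S)$ are both at most $1-c_0/2\le1-\eta$. By \eqref{eq:lambda}, $a(S),b(S)\le2-\eta$.
\end{proof}

\section{Gap Amplification}\label{sec:gap}

We now prove the result on which all of our lower bounds rest.

\begin{theorem}\label{thm:gap}
Assume H. For every $\varepsilon\in(0,1/2)$, \textsc{Gap Ordering}$(\varepsilon)$ has no polynomial-time algorithm.
\end{theorem}

In the satisfiable case of Proposition~\ref{prop:ks}, the neighborhood of the special set may be far denser than the set itself. We need the two densities to be almost equal. The proof has four steps.
\begin{enumerate}
\item \textbf{Sprinkling.} Turn a $(p,q)$-narrow graph into a $(\frac12,\frac12+\eta)$-narrow graph, with $\eta$ roughly $\sqrt q$. This multiplies $\log|G|$ by $O(1/p)$. We first do so with constant $p$ and $q$.
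\item \textbf{Powering.} Obtain from the result a $(p,q)$-narrow graph in which $p$ tends to $0$ and $q$ is almost as small as $p$.
\item \textbf{Sprinkling Again.} Now $\eta$ is roughly $\sqrt p$ and $\log|G|$ is roughly $1/p$. This is the source of the exponent $1/2$.
\item \textbf{Ordering.} Pass from one set of density $1/2$ to prefixes of every density.
\end{enumerate}
Each step must also preserve expansion in the unsatisfiable case.

\paragraph{An Isoperimetric Inequality.}
The next lemma is a form of Talagrand's inequality \cite{Talagrand}; see \cite{BG} for general product spaces. We need it only for symmetric functions, where the proof is short. All random choices below are uniform and independent.

\begin{lemma}\label{lem:iso}
If $f:Y^{m}\to\{0,1\}$ is invariant under permuting its coordinates, then
\[\Var f\le\sqrt m\;\E_{\by\in Y^{m-1}}\sqrt{\Var_{y\in Y}f(\by y)}.\]
\end{lemma}
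\begin{proof}
Let $\Delta_i=\E[f\mid y_1,\dots,y_i]-\E[f\mid y_1,\dots,y_{i-1}]$, so that $\Var f=\sum_i\E[f\Delta_i]$.

Fix $y_1,\dots,y_{i-1}$. For each $j\ge i$, project the resulting function onto the mean-zero functions of $y_j$ alone. These $m-i+1$ projections are orthogonal and, by symmetry, have equal norms. The first of them is $\Delta_i$. A Boolean function has variance at most $1/4$, so $\E_{y_i}\Delta_i^2\le1/(4(m-i+1))$.

Now fix all coordinates except $y_i$. Since $\E_{y_i}\Delta_i=0$, the Cauchy--Schwarz inequality gives
\[\E_{y_i}[f\Delta_i]\le\frac{\sqrt{\Var_{y_i}f}}{2\sqrt{m-i+1}}.\]
By symmetry, the expectation of the numerator does not depend on $i$. Summing over $i$ and using $\sum_{j=1}^m1/(2\sqrt j)\le\sqrt m$ proves the lemma.
\end{proof}

\paragraph{Sprinkling.}
A new left vertex is a tuple of about $1/p$ old left vertices. A new right vertex is a slightly longer tuple of old left vertices, together with a few old right vertices.

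\begin{lemma}\label{lem:sprinkle}
Let $0<p\le q$ with $1/p$ an integer, let $0<\delta\le1/4$, and suppose that $\eta=600\sqrt q\,\ln(1/\delta)$ is at most $1$. From $G$, one can construct in time $(|G|/p)^{O(1/p)}$ a bipartite graph $G'$ such that:
\begin{enumerate}
\item if $G$ is $(p,q)$-narrow, then $G'$ is $(\frac12,\frac12+\eta)$-narrow;
\item if $G$ is $(\delta^2p/512,\frac34)$-expanding, then $G'$ is $(\delta,1-\delta)$-expanding.
\end{enumerate}
\end{lemma}
\begin{proof}
By cloning, assume that $p|Y|$ is an integer. Let $d$ be the least integer with $(1-p)^d\le1/2$, and note that $d\le1/p$. Set
\[\sigma=\frac{\sqrt q}{16},\qquad \ell=\Big\lceil\frac qp\Big\rceil,\qquad r=\Big\lceil\frac{12}{\sigma}\ln\frac1\delta\Big\rceil,\qquad D=d+r\ell.\]
Then $rq\le193\sqrt q\ln(1/\delta)$ and $r\ell p\le2rq\le1$. In particular, $r\le D\le2/p$.

Let $\by$ be a sequence over $Y$ and $\bx$ a sequence over $X$. We say that $(\by,\bx)$ \emph{covers} $\bv\in Y^d$ if every entry of $\bv$ occurs in $\by$ or has a neighbor in $\bx$. The graph $G'$ has left side $Y^d$ and right side $Y^D\times X^r$, and each right vertex is adjacent to the tuples that it covers. The time bound follows from $r\le D\le2/p$.

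\medskip\noindent\emph{Item 1.} Take $S\subseteq Y$ with $\nu(S)=p$ and $\nu(\Gamma(S))\le q$. The tuples in $Y^d$ with an entry in $S$ have density at least $1/2$. If $(\by,\bx)$ covers such a tuple, then $\by$ meets $S$ or $\bx$ meets $\Gamma(S)$. The first $d-1$ entries of $\by$ meet $S$ with probability less than $1/2$. Hence the neighborhood has density at most
\[\tfrac12+p+r\ell p+rq\le\tfrac12+q+3rq\le\tfrac12+\eta.\]

\noindent\emph{Item 2.} Put $\alpha=\delta^2p/512$, and fix $A\subseteq Y^d$ with $\nu(A)\ge\delta$. Call $(\by,\bx)$ \emph{good} if it covers some member of $A$. Goodness does not depend on the order of the entries, and it is preserved by appending entries. Define
\[u(j,\bx)=\Pr_{\by\in Y^j}[(\by,\bx)\text{ is good}].\]
Every tuple covers itself, so $u(j,\bx)\ge\delta$ for all $j\ge d$. We show that appending $\ell$ left vertices and one right vertex is likely to increase $u$ substantially.

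\begin{claim}
Let $d\le j_0\le D-\ell$. Suppose that $u_0=u(j_0,\bx)\le1-\delta/2$, and put $z=\min\{u_0,1-u_0\}$. Then $u(j_0+\ell,\bx x)\ge u_0+\sigma z$ for at least half of the vertices $x\in X$.
\end{claim}

If $u(j_0+\ell,\bx)\ge u_0+\sigma z$, the claim holds for every $x$. Otherwise, there is $j$ with $j_0\le j<j_0+\ell$ and
\[u(j+1,\bx)-u(j,\bx)\le\sigma z/\ell.\]
Let $f:Y^{j+1}\to\{0,1\}$ indicate the sequences that are good together with $\bx$. Its mean lies in $[u_0,u_0+\sigma z]\subseteq[z/2,1-z/2]$, so $\Var f\ge z/4$.

For $\by\in Y^j$, call $y\in Y$ \emph{pivotal} if $(\by y,\bx)$ is good but $(\by,\bx)$ is not. Let $\pi(\by)$ be the density of the pivotal vertices. Then $\Var_yf(\by y)\le\pi(\by)$, and $\E\pi=u(j+1,\bx)-u(j,\bx)\le\sigma z/\ell$. Let $B=\{\by\in Y^j:\pi(\by)\ge\alpha\}$. By Lemma~\ref{lem:iso} and Cauchy--Schwarz,
\[\frac z4\le\sqrt D\;\E\sqrt\pi\le\sqrt{D\alpha}+\sqrt{D\,\nu(B)\,\sigma z/\ell}.\]
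Since $z\ge\delta/2$, we have $\sqrt{D\alpha}\le\delta/16\le z/8$. Using $\ell/D\ge q/2=128\sigma^2$, we obtain
\[\nu(B)\ge\frac{z\ell}{64\sigma D}\ge2\sigma z.\]

Fix $\by\in B$. As $G$ is $(\alpha,\frac34)$-expanding, at least three quarters of the vertices $x\in X$ have a pivotal neighbor $y$. For such $x$, any tuple covered by $(\by y,\bx)$ is also covered by $(\by,\bx x)$, so $(\by,\bx x)$ is good. By Markov's inequality, for at least half of all $x$, the pair $(\by,\bx x)$ is good for at least half of the sequences $\by\in B$. None of these sequences is good with $\bx$ alone. For these $x$,
\[u(j_0+\ell,\bx x)\ge u(j,\bx x)\ge u(j,\bx)+\nu(B)/2\ge u_0+\sigma z,\]
which proves the claim.

Now choose $x_1,\dots,x_r$ at random, and put $U_i=u(d+i\ell,x_1\cdots x_i)$. This sequence is nondecreasing, and $U_0\ge\delta$. Call step $i$ a \emph{success} if $U_{i-1}>1-\delta/2$ or $U_i\ge U_{i-1}+\sigma\min\{U_{i-1},1-U_{i-1}\}$. By the claim, each step succeeds with probability at least $1/2$, conditioned on any history. By Hoeffding's bound, there are at least $r/4$ successes, except with probability $e^{-r/8}\le\delta/2$.

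While $U_i<1/2$, each success multiplies it by at least $1+\sigma\ge e^{\sigma/2}$. So $\lceil\frac2\sigma\ln\frac1{2\delta}\rceil$ successes bring it to at least $1/2$. A further $\lceil\frac1\sigma\ln\frac1\delta\rceil$ successes bring $1-U_i$ down to at most $\delta/2$. The sum of these two numbers is at most $\frac3\sigma\ln\frac1\delta\le r/4$. Therefore, in $G'$,
\[\nu(\Gamma(A))=\E U_r\ge(1-\delta/2)^2\ge1-\delta.\qedhere\]
\end{proof}

\paragraph{Powering.}
In a high power of $G$, a set might fail to expand because it is very sparse in a few coordinates. Adding a small proportion of universal vertices limits the loss in such coordinates.

\begin{lemma}\label{lem:power}
Let $K\ge2$ and $h\ge1$ be integers, and put $\kappa=1/K$, $\delta=\kappa^K/2$ and $p=2^{-h}$. From $G$, one can construct in time $(K|G|)^{O(hp^{-5\kappa})}$ a bipartite graph $G'$ such that:
\begin{enumerate}
\item if $G$ is $(\frac12,\frac12+\kappa)$-narrow, then $G'$ is $(p,3p^{1-11\kappa})$-narrow;
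\item if $G$ is $(\delta,1-\delta)$-expanding, then $G'$ is $(p^3,\frac34)$-expanding.
\end{enumerate}
\end{lemma}
\begin{proof}
Replace each right vertex by $K-1$ twins. Then add right vertices adjacent to all of $Y$, so that they form a $\kappa$ fraction of the right side. Call this graph $\widehat G$. Let $z=\lceil2p^{-5\kappa}\rceil\le3p^{-5\kappa}$. The left side of $G'$ is $Y^h$, and its right side consists of all $z$-tuples of right vertices of $\widehat G^h$. A left vertex is adjacent to a tuple if, in $\widehat G^h$, it is adjacent to at least one entry.

\medskip\noindent\emph{Item 1.} The graph $\widehat G$ is $(\frac12,\frac12+2\kappa)$-narrow, say with the set $S$. Then $S^h$ has density at least $p$. Since $1+4\kappa\le2^{6\kappa}$, its neighborhood in $G'$ has density at most $z(\frac12+2\kappa)^h\le zp^{1-6\kappa}\le3p^{1-11\kappa}$.

\medskip\noindent\emph{Item 2.} The graph $\widehat G$ is still $(\delta,1-\delta)$-expanding. Given $f:Y\to[0,1]$, let $g(x)$ be the maximum of $f$ over the neighbors of $x$ in $\widehat G$, or $0$ if there are none. We first show that
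\begin{equation}\label{eq:one}
\E g^\kappa\ge(\E f/4)^\kappa.
\end{equation}
Suppose that $f\ge\E f/2$ on a set of density at least $\delta$. Then $g\ge\E f/2$ on a set of density at least $1-\delta\ge1-\kappa/2\ge2^{-\kappa}$, and \eqref{eq:one} follows. Otherwise, $\E f\le\E f/2+\delta\max f$, so $\max f\ge\E f/(2\delta)$. In this case, the universal vertices alone contribute at least $\kappa(2\delta)^{-\kappa}(\E f)^\kappa=(\E f)^\kappa$ to $\E g^\kappa$.

Next, we show by induction on $i$ that every $A\subseteq Y^i$ satisfies
\[\nu(\Gamma(A))\ge(4^{-i}\nu(A))^\kappa\quad\text{in }\widehat G^i.\]
The case $i=0$, a single edge, is trivial. For the step, let $A_y$ be the section of $A$ at first coordinate $y$, and let $f(y)=\nu(A_y)$. The section of $\Gamma(A)$ at $x$ contains $\Gamma(A_y)$ for every neighbor $y$ of $x$. So it has density at least $(4^{-(i-1)}g(x))^\kappa$. Averaging over $x$ and applying \eqref{eq:one} completes the induction.

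Thus a set of density at least $p^3$ has a neighborhood of density at least $p^{5\kappa}$ in $\widehat G^h$. In $G'$, its neighborhood has density at least $1-(1-p^{5\kappa})^z\ge1-e^{-2}>3/4$.
\end{proof}

\paragraph{Ordering.}
The last step is a plain product.

\begin{lemma}\label{lem:order}
Suppose that both sides of $G$ have even size. If $G$ is $(\frac12,\frac12+\eta)$-narrow, then $G^h$ is $(h\eta+2^{-h})$-ordered. If $G$ is $(\delta,1-\delta)$-expanding, then $G^h$ is $h\delta$-dispersing.
\end{lemma}
\begin{proof}
The second statement follows from Observation~\ref{obs:prod}. For the first, choose $S\subseteq Y$ and $T\supseteq\Gamma(S)$ with $\nu(S)=\frac12\le\nu(T)\le\frac12+\eta$. Label each vertex of $G^h$ by the $h$-bit integer whose $i$th bit indicates whether its $i$th coordinate lies in $S\cup T$.

On every edge, the right label is at least the left label. A random left label is uniform, and a random right label is within total variation distance $h\eta$ of uniform. Order the left side by decreasing label. Consider a prefix whose last label is $v$, and let $\theta$ be the fraction of $h$-bit integers greater than $v$. The prefix has density at least $\theta$. All its neighbors have label at least $v$, so their density is at most $\theta+2^{-h}+h\eta$.
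\end{proof}

It remains to choose the parameters.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Fix an integer $K\ge10/\varepsilon$, and let $\kappa=1/K$ and $\delta=\kappa^K/2$. Choose $\gamma\le1/4$ with $600\sqrt\gamma\ln(1/\delta)\le\kappa$, and let $\tau=\delta^2/1024$. Let $\xi>0$ be arbitrary. Apply Proposition~\ref{prop:ks} to a formula of size $s$, which we may assume is large.

We may also assume that $\beta\le\gamma$. Indeed, adding $(j-1)|Y|$ left vertices adjacent to all of $X$ replaces $\beta$ by $\beta/j$ in both cases of the proposition. Put $p_0=1/\lceil1/\beta\rceil\in[\beta/2,\beta]$. The graph is $(p_0,\gamma)$-narrow if the formula is satisfiable, and $(\delta^2p_0/512,\frac34)$-expanding otherwise. Below, we always list the two cases in this order.
\begin{enumerate}
\item Lemma~\ref{lem:sprinkle}, with the constants $p_0,\gamma,\delta$, gives in polynomial time a graph $G_1$ that is $(\frac12,\frac12+\kappa)$-narrow or $(\delta,1-\delta)$-expanding. By cloning, assume $|G_1|\ge s$. Let $L=\log|G_1|=O(s^\xi)$.
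\item Let $h=K\lceil\log L\rceil$ and $p=2^{-h}$, so that $L\le p^{-\kappa}\le2L$. Put $q=3p^{1-11\kappa}$. Lemma~\ref{lem:power} gives a graph $G_2$ that is $(p,q)$-narrow or $(p^3,\frac34)$-expanding, with $\log|G_2|=O(hp^{-6\kappa})$.
\item Apply Lemma~\ref{lem:sprinkle} to $G_2$ with $p$, $q$, and $\sqrt p$ in place of $\delta$. For large $s$, its conditions hold and $p^3\le p^2/512$. We obtain a graph $G_3$ that is $(\frac12,\frac12+O(h\sqrt q))$-narrow or $(\sqrt p,1-\sqrt p)$-expanding, with $\log|G_3|=O(hp^{-1-6\kappa})$.
\item Clone $G_3$ so that its sides have the same even size, and let $G_4$ be the $h$th power of the result. By Lemma~\ref{lem:order}, $G_4$ is $\eta'$-ordered or $\eta'$-dispersing, where $\eta'=O(h^2p^{1/2-5.5\kappa})$. Its sides have size $N$ with $\log N=O(h^2p^{-1-6\kappa})$.
\end{enumerate}
Recall that $h=\log(1/p)$. So for large $s$, we have $\eta'\le p^{1/2-6\kappa}$ and $\log N\le p^{-1-7\kappa}$. Since $(1+7\kappa)(\frac12-10\kappa)\le\frac12-6\kappa$, it follows that
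\[\eta'\le(\log N)^{-1/2+10\kappa}\le(\log N)^{-1/2+\varepsilon}.\]
Thus $G_4$ is an instance of \textsc{Gap Ordering}$(\varepsilon)$ equivalent to the formula.

The construction takes time $2^{O(p^{-2})}$, and $p^{-2}\le(2L)^{2K}=O(s^{2K\xi})$. A polynomial-time algorithm for \textsc{Gap Ordering}$(\varepsilon)$ would therefore decide SAT in time $2^{O(s^{2K\xi})}$. As $K$ depends only on $\varepsilon$ and $\xi$ is arbitrary, this contradicts H.
\end{proof}

\section{Hardness}\label{sec:hard}

We now match both bounds of Section~\ref{sec:alg}. The two theorems hold even for complete preference lists.

\begin{theorem}\label{thm:hardratio}
Assume H. For every $\varepsilon\in(0,1/2)$, no polynomial-time algorithm approximates \BSM\ within $2-(\log n)^{-1/2+\varepsilon}$.
\end{theorem}

\begin{theorem}\label{thm:hardadd}
Assume H, and fix $\varepsilon\in(0,1/2)$ and rationals $o_M,o_W\in[0,1)$. No polynomial-time algorithm, given an instance and $k\ge\Bal$, finds a stable matching of balance at most $k+(1-\varepsilon)\sqrt{t_{\min}t_{\max}}$. This holds even on a family of inputs with $O_M/k\to o_M$ and $O_W/k\to o_W$.
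\end{theorem}

One reduction proves both. Let $G$ be an instance of \textsc{Gap Ordering}$(\varepsilon/2)$, with $N$ large and $\eta=(\log N)^{-1/2+\varepsilon/2}$. Put
\[g=\sqrt{(1-o_M)(1-o_W)},\qquad a=1-o_M+g,\qquad b=1-o_W+g,\qquad\theta=\frac{1-o_M}{a}.\]
Then $a,b\le2$, and $o_M+a\theta=o_W+b(1-\theta)=1$.

\subsection{Reduction}

We borrow two devices from \cite{GRSZ}: a vertex is represented by two couples who may exchange partners, and dummy couples are used to lengthen lists. An exchange at a left vertex will help the women. It will force exchanges at the neighboring right vertices, and these hurt the men.

Create $2N^2$ dummy couples, whose two members rank each other first. For $z\in[0,2]$, let $\widetilde M(z)$ and $\widetilde W(z)$ list the first $\lfloor zN^2\rfloor$ dummy men and dummy women, respectively. For every vertex $v$ of $G$, create men $m_v,m'_v$ and women $w_v,w'_v$. For $x\in X$ and $y\in Y$, their lists begin as follows, with sets ordered arbitrarily.
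\[
\begin{array}{rl@{\qquad}rl}
m_x:& w_x,\ \widetilde W(a),\ w'_x & m_y:& w_y,\ \{w_x:x\in\Gamma(y)\},\ w'_y\\[2pt]
m'_x:& \widetilde W(o_M),\ w'_x,\ w_x & m'_y:& w'_y,\ w_y\\[2pt]
w_x:& m'_x,\ \{m_y:y\in\Gamma(x)\},\ m_x & w_y:& m'_y,\ \widetilde M(b),\ m_y\\[2pt]
w'_x:& m_x,\ m'_x & w'_y:& \widetilde M(o_W),\ m_y,\ m'_y
\end{array}
\]
Complete every list by appending the missing people in any order. The instance has $n=4N^2+8N$ people.

\subsection{The Costs}

In a matching, call $v$ \emph{straight} if the pairs $(m_v,w_v)$ and $(m'_v,w'_v)$ are present. Call it \emph{crossed} if $(m_v,w'_v)$ and $(m'_v,w_v)$ are present. For $S\subseteq Y$ and $T\subseteq X$, let $\mu_{S,T}$ be the matching that contains the dummy couples, crosses the vertices of $S\cup T$, and leaves all other vertices straight.

\begin{lemma}\label{lem:structure}
The stable matchings are exactly the matchings $\mu_{S,T}$ with $\Gamma(S)\subseteq T$.
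\end{lemma}
\begin{proof}
No dummy belongs to a pair blocking $\mu_{S,T}$. The men of a straight vertex and the women of a crossed vertex have their best non-dummy partners. So a blocking pair must join a man of a crossed vertex to a woman of a straight vertex. By the lists, the pairs of this kind that block are exactly the pairs $(m_y,w_x)$ with $y\in S$ and $x\in\Gamma(y)\setminus T$. Thus $\mu_{S,T}$ is stable if and only if $\Gamma(S)\subseteq T$.

Now let $\mu$ be any stable matching. It contains all dummy couples, since their members rank each other first. Consequently, $\mu_{Y,X}$ is woman-optimal. By Proposition~\ref{prop:rot}, every man does at least as well in $\mu$ as in $\mu_{Y,X}$, so his partner lies in the displayed part of his list. Hence $m_x$ and $m'_x$ take both $w_x$ and $w'_x$, for every $x\in X$. This leaves only $w_y$ and $w'_y$ for $m_y$ and $m'_y$. So $\mu$ has the form $\mu_{S,T}$.
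\end{proof}

Apart from the displayed blocks of dummies, each of the $8N$ non-dummy people contributes at most $N+2$ to the costs. Each dummy contributes $1$. Counting the blocks gives the following.

\begin{corollary}\label{cor:costs}
Up to additive errors of $O(N^2)$,
\[c_M(\mu_{S,T})=(o_M+a\,\nu(T))N^3,\qquad c_W(\mu_{S,T})=(o_W+b\,(1-\nu(S)))N^3.\]
In particular, up to the same errors, $O_M=o_MN^3$ and $O_W=o_WN^3$.
\end{corollary}

\subsection{Correctness}

\begin{lemma}\label{lem:yes}
If $G$ is $\eta$-ordered, then $\Bal\le(1+3\eta)N^3$.
\end{lemma}
\begin{proof}
Let $S$ be the prefix of length $\lceil\theta N\rceil$, and let $T=\Gamma(S)$. Then $\mu_{S,T}$ is stable, $\nu(S)\ge\theta$, and $\nu(T)\le\theta+1/N+\eta$. By Corollary~\ref{cor:costs}, both costs are at most $(1+2\eta)N^3+O(N^2)$.
\end{proof}

\begin{lemma}\label{lem:no}
If $G$ is $\eta$-dispersing, then $\Bal\ge(1+g-3\eta)N^3$.
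\end{lemma}
\begin{proof}
Let $\mu_{S,T}$ be stable. No edge joins $S$ to $X\setminus T$, so $\nu(S)\le\eta$ or $\nu(T)\ge1-\eta$. Since $o_M+a=o_W+b=1+g$, one of the two costs is at least $(1+g-2\eta)N^3-O(N^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardratio}]
Take $o_M=o_W=0$, so that $g=1$. The bounds of Lemmata~\ref{lem:yes} and~\ref{lem:no} have ratio $(2-3\eta)/(1+3\eta)\ge2-9\eta$. Since $\log n=\Theta(\log N)$, we have $9\eta<(\log n)^{-1/2+\varepsilon}$ for large $N$. An algorithm with the stated ratio would thus contradict Theorem~\ref{thm:gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hardadd}]
Let $k=\lceil(1+3\eta)N^3\rceil$. By Corollary~\ref{cor:costs}, $O_M/k\to o_M$, $O_W/k\to o_W$, and
\[k+(1-\varepsilon)\sqrt{t_{\min}t_{\max}}=(1+(1-\varepsilon)g+o(1))N^3.\]
Run the supposed algorithm up to its time bound, and accept if it returns a stable matching whose balance is at most this value. If $G$ is $\eta$-ordered, then $k\ge\Bal$, so we accept. If $G$ is $\eta$-dispersing, then no such matching exists by Lemma~\ref{lem:no}. This contradicts Theorem~\ref{thm:gap}.
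\end{proof}

\section{Vertex Cover}\label{sec:vc}

Finally, we apply Theorem~\ref{thm:gap} to \VC\ and its above-guarantee version. Let $\mathrm{vc}(J)$ be the size of a minimum vertex cover of a graph $J$, and $\mathrm{mm}(J)$ the size of a maximum matching. \textsc{Min 2CNF Deletion} asks for an assignment that violates the fewest clauses of a 2CNF formula with $n$ variables; clauses may be repeated.

\begin{theorem}\label{thm:vc}
Assume H, and let $\varepsilon\in(0,1/2)$. No polynomial-time algorithm approximates \VC\ on $n$-vertex graphs within $2-(\log n)^{-1/2+\varepsilon}$. Neither $\mathrm{vc}(J)-\mathrm{mm}(J)$ nor \textsc{Min 2CNF Deletion} can be approximated in polynomial time within $(\log n)^{1/2-\varepsilon}$.
\end{theorem}

Let $G$, $N$ and $\eta$ be as in Section~\ref{sec:hard}. The vertices of $J$ are the pairs $(y,x)\in Y\times X$ that are \emph{not} edges of $G$. Two vertices $(y,x)$ and $(y',x')$ are adjacent if both $yx'$ and $y'x$ are edges of $G$. This graph has no loops. It is a version of the graph of incomparable pairs from the dimension theory of posets \cite{FT}.

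\begin{lemma}\label{lem:is}
If $G$ is $\eta$-ordered, then $J$ has an independent set of size at least $(\frac12-2\eta)N^2$. If $G$ is $\eta$-dispersing, then every independent set of $J$ has size at most $2\eta N^2$.
\end{lemma}
\begin{proof}
In the first case, let $y_1,\dots,y_N$ be the ordering, and put
\[I=\{(y_i,x):x\notin\Gamma(\{y_1,\dots,y_i\})\}.\]
If $(y_i,x),(y_j,x')\in I$ with $i\le j$, then $y_ix'$ is not an edge of $G$. So $I$ is independent. Its size is at least $\sum_{i=1}^N(N-i-\eta N)\ge(\frac12-2\eta)N^2$.

In the second case, let $G^{\top}$ be $G$ with its sides exchanged. By Observation~\ref{obs:prod}, $G\otimes G^{\top}$ is $2\eta$-dispersing. Its sides are $Y\times X$ and $X\times Y$. Let $I\subseteq V(J)$ have more than $2\eta N^2$ elements. Then some edge of the product joins $I$ to $\{(x',y'):(y',x')\in I\}$. This gives $(y,x),(y',x')\in I$ such that $yx'$ and $y'x$ are edges of $G$, so $I$ is not independent.
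\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Let $n=|J|\le N^2$. If $n<N^2/3$, then $G$ is not $\eta$-ordered by Lemma~\ref{lem:is}, and we can reject. Otherwise, the lemma gives $\mathrm{vc}(J)\le(\frac12+2\eta)n$ in the ordered case, and $\mathrm{vc}(J)\ge(1-6\eta)n$ in the dispersing case. The ratio of these bounds is at least $2-20\eta$. As $\log n=\Theta(\log N)$, the first statement follows from Theorem~\ref{thm:gap}.

Next, compute a maximum matching of $J$. If $\mathrm{mm}(J)<(\frac12-3\eta)n$, then $\mathrm{vc}(J)\le2\,\mathrm{mm}(J)<(1-6\eta)n$, and we can accept. Otherwise, $\mathrm{vc}(J)-\mathrm{mm}(J)$ is at most $5\eta n$ in the ordered case, and at least $(\frac12-6\eta)n$ in the dispersing case. The ratio is $\Omega(1/\eta)$, which exceeds $(\log n)^{1/2-\varepsilon}$ for large $N$.

To pass to \textsc{Min 2CNF Deletion}, take a variable $z_v$ for every vertex of $J$. Include $n+1$ copies of $(z_u\vee z_v)$ for every edge $uv$, the clause $(\neg z_u\vee\neg z_v)$ for every edge of the matching, and the clause $(\neg z_v\vee\neg z_v)$ for every unmatched vertex. An assignment whose true variables form a vertex cover $C$ violates exactly $|C|-\mathrm{mm}(J)$ clauses. Any other assignment violates more than $n$ clauses. So the optimum is $\mathrm{vc}(J)-\mathrm{mm}(J)$, and the same lower bound applies.
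\end{proof}

\end{document}
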